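\documentclass{llncs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,algorithm,algpseudocode}
\numberwithin{equation}{section}

\newcommand*\Ent{\operatorname{Ent}}
\newcommand*\Ret{\operatorname{Ret}}
\newcommand*\low{\operatorname{low}}
\newcommand*\Prob{\mathbb P}
\newcommand*\Exp{\mathbb E}

\title{The conformal dimension of a hyperbolic group is computable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The Ahlfors regular conformal dimension of the boundary is a basic
quasi-isometry invariant of hyperbolic groups. We show that it can be computed
to any precision from a finite presentation. The main step is a complete system
of finite certificates for lower bounds, which we derive from a finiteness
theorem for isometric actions.
\end{abstract}

\section{Introduction}

Conformal dimension was introduced by Pansu~\cite{Pansu}, and its Ahlfors
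regular version by Bourdon and Pajot~\cite{BP}. For a hyperbolic group $G$ it is
a real number $Q(G)$ which distinguishes groups with homeomorphic boundaries,
governs $\ell^p$-cohomology~\cite{BK15}, and enters the analytic approach to
Cannon's conjecture~\cite{BonkK}. Much work has therefore gone into determining
it. Its value is known for uniform rank one lattices~\cite{Pansu} and for
certain Fuchsian buildings~\cite{Bourdon}, and there is a formula for splittings
over elementary subgroups~\cite{CM}. There are estimates for polygonal complexes
and Coxeter groups~\cite{BK13,BK15}, for small cancellation and random
groups~\cite{Mackay}, and for other buildings~\cite{LN}. To our knowledge, it
has remained open whether $Q(G)$ can be approximated by an algorithm in general,
and even whether it is always a computable number.

The closest general result is due to Keith and Kleiner and to Carrasco
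Piaggio~\cite{Car13}: $Q(G)$ is the critical exponent of a sequence of finite
optimisation problems, the combinatorial moduli. (See~\cite{Nek} for a recent
treatment of self-similar groups.) These moduli are
submultiplicative~\cite{BK13,Car13}, so one small modulus proves an upper bound.
A large modulus at one scale gives no such information about later scales.
Two-sided estimates have been obtained from additional structure, as for the
Sierpi\'nski carpet~\cite{Kwapisz}.

In this paper we supply the missing lower bounds for all hyperbolic groups.
We prove the following.
\begin{enumerate}
\item There is an algorithm which, given a finite presentation of an infinite
  hyperbolic group $G$ and a rational $\varepsilon>0$, computes $Q(G)$ with
  error at most $\varepsilon$ (Theorem~\ref{th:main}).
\item For one-ended $G$, every inequality $1<p<Q(G)$ is witnessed by a
  \emph{$p$-certificate}, made of finitely many elements and relations of $G$.
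  A $p$-certificate proves $p\le Q(G)$, and for rational $p$ it can be verified
  by a finite computation (Theorem~\ref{th:lower}).
\item Both results rest on a \emph{finiteness theorem}: if a piece of an
  isometric orbit is precompact, branches uniformly, and its pairs of points
  have few common returns, then it is finite (Theorem~\ref{th:finite}).
\end{enumerate}

Section~\ref{sec:mod} treats upper bounds and constructs a random continuum of
small energy. Section~\ref{sec:finite} proves the finiteness theorem by an
entropy argument. In Section~\ref{sec:fix} the two are combined to produce a
subgroup with a fixed point property. Section~\ref{sec:cert} turns this subgroup
into a certificate and presents the algorithm. Three routine proofs are given in
the appendix.

\section{Preliminaries}\label{sec:prelim}

A metric space is \emph{Ahlfors $s$-regular} if it carries a measure giving each
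ball of radius $r$, up to the diameter, mass comparable to $r^s$. The number
$Q(G)$ is the infimum of those $s$ for which $\partial G$, with a visual metric,
is quasisymmetric to an Ahlfors $s$-regular space.

If $G$ is infinite, $Q(G)$ is the maximum of $Q$ over the one-ended vertex
groups of a Stallings--Dunwoody decomposition, and is $0$ if there are
none~\cite[Theorem~1.3]{CM}. This decomposition can be computed from a
presentation~\cite{DG}. \emph{We therefore assume from now on that $G$ is
one-ended}, and write $Q=Q(G)$. Then $1\le Q<\infty$.

For a function $\rho$ and a finite set $X$ we put
$\rho(X)=\sum_{x\in X}\rho(x)$. Shannon entropy is denoted by $\Ent$ and mutual
information by $I$. The exponent conjugate to $p$ is $q=p/(p-1)$.

\subsection*{Basic notions of hyperbolic geometry}

Let $d$ be the word metric, $|g|=d(e,g)$, and let $B_n,S_n\subseteq G$ be the
ball and sphere of radius $n$ about $e$. The Gromov product is
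$(x|y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$, and $(x|y)=(x|y)_e$. From a
presentation one can solve the word problem and compute an integer $\delta\ge1$
with the following property~\cite{Pap}: for points $x'\in[w,x]$ and
$y'\in[w,y]$ on geodesics in the Cayley graph,
\begin{equation}\label{eq:thin}
 d(w,x')=d(w,y')\le(x|y)_w\implies d(x',y')\le\delta .
\end{equation}
It follows that
\begin{equation}\label{eq:four}
 (x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta .
\end{equation}
Induction with~\eqref{eq:four} gives the usual local-to-global principle. If
$d(g_i,g_{i+1})>2\kappa+3\delta$ and $(g_{i-1}|g_{i+1})_{g_i}\le\kappa$ for all
$i$, then for $0\le i<j$
\begin{equation}\label{eq:ltg}
 (g_0|g_j)_{g_i}\le\kappa+2\delta,\quad
 d(g_0,g_{i+1})\ge d(g_0,g_i)+d(g_i,g_{i+1})-2\kappa-2\delta .
\end{equation}
For $n\le|g|$ let $\pi_n(g)\in S_n$ be given by the prefix of length $n$ of the
shortlex word for $g$. Thus $\pi_m\pi_n=\pi_m$ for $m\le n$, and taking prefixes
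does not increase $(x|y)$. A set $O\subseteq G$ has \emph{polynomial growth} if
$|O\cap B_n|$ is bounded by a polynomial in $n$.

\subsection*{Three known results}

Let $\mathcal U_k$ be the cover of $\partial G$ by the balls of radius $2^{-k}$
about a maximal $2^{-k}$-separated set. Let $\lambda$ be the right regular
representation, $(\lambda(h)f)(y)=f(yh)$, and put
$\lambda(\nu)=\sum_h\nu(h)\lambda(h)$.
\begin{description}
\item[(F1)] (Keith--Kleiner, Carrasco Piaggio~\cite{Car13}; stated
  in~\cite[Section~2]{BK15}.) There is $d_0>0$ with the following property. Let
  $p\ge1$. If there are $\rho_k:\mathcal U_k\to[0,\infty)$ with
  $\|\rho_k\|_p\to0$ and $\sum_{U\cap\gamma\ne\emptyset}\rho_k(U)\ge1$ for all
  curves $\gamma$ of diameter at least $d_0$, then $Q\le p$.
\item[(F2)] (\cite[Theorem~3.8]{BK15}.) If $p>Q$, any two points of $\partial G$
  are separated by a continuous $u:G\cup\partial G\to\mathbb R$ of \emph{finite
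  $p$-energy}, that is, with $\lambda(h)u-u\in\ell^p(G)$ for all $h\in G$.
\item[(F3)] (Rapid decay~\cite{Jol,dlH}.) There is $C$ such that $\lambda(\nu)$
  has norm at most $C(1+n)^C\|\nu\|_2$ on $\ell^2(G)$ whenever $\nu$ is
  supported in $B_n$.
\end{description}
If $\nu$ is a probability measure on $B_n$ and $1<p<\infty$, interpolating (F3)
with the trivial bounds on $\ell^1$ and $\ell^\infty$ gives
\begin{equation}\label{eq:rd}
 \|\lambda(\nu)\|_{\ell^p\to\ell^p}\le C(1+n)^C\|\nu\|_\infty^{\beta},
 \qquad\beta=\min\{1/p,1/q\}.
\end{equation}

\section{Combinatorial moduli}\label{sec:mod}

We begin with a version of the moduli of~\cite{BK13,Car13} that lives in the
Cayley graph. The results up to Theorem~\ref{th:upper} are effective forms of
known arguments.

\begin{definition}
A set $X\subseteq S_n$ is \emph{connected} if any two of its points are joined
by a path in $X$ with steps of length at most $\delta$. It is an
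\emph{$n$-trace} if moreover it contains $x,y$ with $(x|y)\le\delta$. Let
$m_n(p)$ be the minimum of $\|\rho\|_p$ over all $\rho:S_n\to[0,\infty)$ with
$\rho(X)\ge1$ for every $n$-trace $X$.
\end{definition}

By~\eqref{eq:thin}, $\pi_n$ maps $N$-traces to $n$-traces when $n\le N-\delta$.
The next lemma expresses self-similarity. Its proof is in the appendix.

\begin{lemma}\label{lem:zoom}
Let $n\le N-\delta$, let $X\subseteq S_N$ be connected and contain two points
with Gromov product at most $n-\delta$, and let $g\in\pi_n(X)$. There is an
$(N-n-\delta)$-trace $X'$ such that for all $k\le N-n-\delta$ and
$h'\in\pi_k(X')$, the point $gh'$ is within $7\delta$ of $\pi_{n+k}(X)$.
\end{lemma}

\begin{lemma}\label{lem:refine}
Put $C_1=|B_{8\delta}|^2$. Let $J$ be a set of levels $n\le N-\delta$ and let
$\rho_n:S_n\to[0,\infty)$ for $n\in J$. There is $\rho:S_N\to[0,\infty)$ with
\[ \|\rho\|_p\le C_1\sum_{n\in J}\|\rho_n\|_p\,m_{N-n-\delta}(p)
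   \quad\text{and}\quad \rho(X)\ge\sum_{n\in J}\rho_n(\pi_nX) \]
for every connected $X\subseteq S_N$ containing two points with Gromov product
at most $\min J-\delta$.
\end{lemma}
\begin{proof}
By summation we may assume $J=\{n\}$. Let $\sigma$ attain $m_{N-n-\delta}(p)$.
Define $\rho(x)$ as the sum of $\rho_n(g)\sigma(h')$ over the pairs
$(g,h')\in S_n\times S_{N-n-\delta}$ with $d(gh',x)\le8\delta$. By
Lemma~\ref{lem:zoom}, each $g\in\pi_nX$ contributes at least
$\rho_n(g)\sigma(X')\ge\rho_n(g)$ to $\rho(X)$.

A pair contributes to at most $|B_{8\delta}|$ points $x$. If it contributes to
$x$, then $(g|x)\ge n-\frac72\delta$, so $d(g,\pi_nx)\le8\delta$. Hence $x$
receives at most $C_1$ contributions, and the norm bound follows from the Schur
test. \qed
\end{proof}

Facts (F1) and (F2) translate into the next statement, also proved in the
appendix.

\begin{lemma}\label{lem:crit}
Let $p>1$. If $m_n(p)\to0$ then $Q\le p$. If $Q<p$ then $m_n(p)\to0$.
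\end{lemma}

\begin{theorem}\label{th:upper}
Let $p>1$. If $C_1m_n(p)<1$ for some $n\ge2\delta$, then $Q\le p$. If $Q<p$,
such an $n$ exists.
\end{theorem}
\begin{proof}
Lemma~\ref{lem:refine} gives $m_N(p)\le C_1m_n(p)\,m_{N-n-\delta}(p)$ for
$N\ge n+\delta$. Both claims now follow from Lemma~\ref{lem:crit}. \qed
\end{proof}

\subsection{Random cones}

\begin{definition}
A \emph{cone} is a sequence $X=(X_n)_{n\ge0}$, where $X_n$ is an $n$-trace and
$\pi_n(X_{n+1})=X_n$. The \emph{loads} of a random cone are the functions
$\varphi_n(g)=\Prob(g\in X_n)$ on $S_n$.
\end{definition}

A cone stands for the set of rays to a continuum in $\partial G$. The next lemma
is a discrete relative of the theorem of Keith and Laakso on weak
tangents~\cite{KL}. Its last step uses nested annuli about a point, as
in~\cite{Car14}.

\begin{lemma}\label{lem:cone}
If $1<p<Q$, there is a random cone with $\|\varphi_n\|_q\to0$.
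\end{lemma}
\begin{proof}
Fix $r\in(p,Q)$ and let $s=r/(r-1)<q$. We claim that for each $m\ge2\delta$ some
random $(m+\delta)$-trace has projections whose loads satisfy
$\|\varphi_n\|_s\le2C_1$ for $2\delta\le n\le m$. Otherwise the minimax theorem
gives weights $\rho_n$ on these levels with
$\sum_n\|\rho_n\|_r\le1/(2C_1)$ and $\sum_n\rho_n(\pi_nX)\ge1$ for all
$(m+\delta)$-traces $X$. The latter then holds for all $N$-traces with
$N\ge m+2\delta$. By Lemma~\ref{lem:refine},
$m_N(r)\le\frac12\max_{2\delta\le n\le m}m_{N-n-\delta}(r)$. So $m_N(r)\to0$,
contradicting Lemma~\ref{lem:crit}. A diagonal limit as $m\to\infty$ now gives a
random cone $X$ with $\sup_n\|\varphi_n\|_s<\infty$.

The sequence $\|\varphi_n\|_\infty$ is non-increasing. If it tends to $0$ we are
done, since
$\|\varphi_n\|_q^q\le\|\varphi_n\|_\infty^{q-s}\|\varphi_n\|_s^s$. Otherwise
K\"onig's lemma gives $z_n\in S_n$ with $\pi_n(z_{n+1})=z_n$ and
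$\inf_n\varphi_n(z_n)>0$. After conditioning on an event of positive probability
we may assume that $z_n\in X_n$ for all $n$.

Let $13\delta\le m\le n\le2m$. By~\eqref{eq:four}, $X_n$ has a point at distance
at least $2n-4\delta$ from $z_n$. Being connected, it contains some $g$ with
$12\delta<d(g,z_n)\le13\delta$. Apply Lemma~\ref{lem:zoom} to $g$ and
$X_{n+m+2\delta}$, making all choices depend only on this finite set. We obtain
a random $(m+\delta)$-trace whose loads at levels $k\le m$ satisfy
\[ \varphi'_{n,k}(h')\le\sum_{g,h}\varphi_{n+k}(h). \]
The sum is over $g\in S_n$ with $12\delta<d(g,z_n)\le13\delta$ and
$h\in S_{n+k}$ with $d(gh',h)\le7\delta$, so it has boundedly many terms. For
each term, $(g|h)\ge n-\frac72\delta$ and
$n-\frac{13}2\delta\le(g|z_n)<n-6\delta$. By~\eqref{eq:four},
\[ n-8\delta\le(h|z_{|h|})\le n-4\delta . \]
Hence a given $h$ occurs for boundedly many $(n,k,g,h')$. With constants
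independent of $m$, it follows that
\[ \sum_{n=m}^{2m}\sum_{k=0}^m\|\varphi'_{n,k}\|_s^s
   \le C\sum_{i\le3m}\|\varphi_i\|_s^s\le C'm . \]
For some $n$ the inner sum is at most $C'$. A diagonal limit gives a random cone
with $\sum_k\|\varphi_k\|_s^s\le C'$, and
$\|\varphi_k\|_q\le\|\varphi_k\|_s\to0$. \qed
\end{proof}

\section{A finiteness theorem}\label{sec:finite}

We now follow an orbit of an isometric action along a cone. Fix the constants
and the alphabet
\[ C_0=|B_{10\delta}|,\quad M=2C_0,\quad \ell=M\delta\ge40\delta,\quad
   A=\{a\in G:\ell\le|a|\le\ell+\delta\}. \]

\subsection{Straight words}

A word $a_1\dots a_n$ over $A$ is \emph{straight} if $|a_ia_{i+1}|\ge2\ell$ for
all $i$. Its inverse word is then straight too. Put $g_i=a_1\cdots a_i$. The
word \emph{follows} $h\in G$ if $(g_i|h)\ge|g_i|-4\delta$ for all $i$.

\begin{lemma}\label{lem:words}
\begin{enumerate}
\item A straight word satisfies $\ell-4\delta\le|g_{i+1}|-|g_i|\le\ell+\delta$.
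\item At most $C_0^n$ straight words of length $n$ follow a given $h$.
\item A straight word of length $n$ follows its value $g_n$. If $r\le n$ and
  $(g_n|h)\ge r(\ell+\delta)$, then its prefix of length $r$ follows $h$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may apply~\eqref{eq:ltg} with $\kappa=\delta$. This gives item~1 and
$(g_i|g_n)\ge|g_i|-3\delta$, which with~\eqref{eq:four} gives item~3. If the
word follows $h$, then $g_i$ is within $5\delta$ of $\pi_{|g_i|-4\delta}(h)$. By
item~1 it is within $10\delta$ of $\pi_{|g_{i-1}|+\ell-8\delta}(h)$. So
$g_{i-1}$ leaves at most $C_0$ choices for $g_i$. \qed
\end{proof}

For a cone $X$ put $T(X)=\bigcup_{i\ge1}X_{i\ell}$. A \emph{child} of
$g\in X_{i\ell}$ is a point $h\in X_{(i+1)\ell}$ with $d(g,h)\le\ell+\delta$.
The increments $g^{-1}h$ along a line of descent form a straight word.

\begin{lemma}\label{lem:children}
Every $g\in T(X)$ has at least $2M$ children.
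\end{lemma}
\begin{proof}
Let $n=|g|$ and take $h_0\in X_{n+\ell}$ with $\pi_n(h_0)=g$.
By~\eqref{eq:four}, some point of $X_{n+\ell}$ is at distance at least
$2\ell=2M\delta$ from $h_0$. By connectedness, $X_{n+\ell}$ has at least $2M$
points $h$ within $2\ell$ of $h_0$. They satisfy $(h|h_0)\ge n$, so they are
children of $g$ by~\eqref{eq:thin}. \qed
\end{proof}

\subsection{Branching paths}

Let $G$ act on the right by isometries on a metric space $E$.

\begin{definition}
A compact set $K\subseteq E$ has \emph{few returns} if for every $\varepsilon>0$
the symmetric set
\[ \Ret_\varepsilon(K)=\{g\in G:\exists y,z\in K\ \ d(y,z)\ge\varepsilon,\
   yg\in K,\ zg\in K\} \]
has polynomial growth.
\end{definition}

For the rest of this section, let $X$ be a cone and $x\in E$, and assume that
$K=\overline{x\,T(X)}$ is compact and has few returns. The set of \emph{states}
$\Sigma\subseteq A\times K$ is the closure of the set of pairs $(g^{-1}h,xh)$,
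where $h$ is a child of $g\in T(X)$. A \emph{successor} of a state $(a,y)$ is a
state $(a',ya')$ with $|aa'|\ge2\ell$. By Lemma~\ref{lem:children} and
finiteness of $A$, every state has at least $2M$ successors.

A \emph{branching path} is a finite or bi-infinite random sequence of states
$s_i=(a_i,y_i)$, each a successor of the previous one, such that
\begin{equation}\label{eq:branch}
 \Prob(a_{i+1}=a\mid s_j,\ j\le i)\le1/M\qquad(a\in A).
\end{equation}
These conditions pass to weak limits. Thus branching paths of lengths tending to
infinity, viewed from an independent uniformly random time, subconverge to a
stationary bi-infinite branching path.

\begin{lemma}\label{lem:code}
In a stationary branching path, $y_0$ is almost surely a function of
$(a_i)_{i>0}$, and also a function of $(a_i)_{i\le0}$.
\end{lemma}
\begin{proof}
By~\eqref{eq:branch} and Lemma~\ref{lem:words}, the product $a_1\cdots a_n$
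takes each value with probability at most $2^{-n}$. So it lies in
$\Ret_\varepsilon(K)$ with probability tending to $0$. Hence almost surely $y_0$
is the only $y\in K$ with $ya_1\cdots a_n\in K$ for all $n$. For the past, use
$(a_{1-n}\cdots a_0)^{-1}$ instead. \qed
\end{proof}

The next lemma is the main step. Two distinct points have so few common returns
that any common journey is predictable at one of its two ends. Branching makes
the beginning of a path unpredictable, and the entropy hypothesis does the same
for its end.

\begin{lemma}\label{lem:atom}
Consider a sequence of branching paths $s_0,\dots,s_L$ with $L\to\infty$ and
\begin{equation}\label{eq:merge}
 \Ent(a_1,\dots,a_L\mid y_L)\ge(1-o(1))\,L\log M .
\end{equation}
Then $\limsup\frac1L\sum_{i\le L}\Prob(y_i=v)>0$ for some $v\in K$.
\end{lemma}
\begin{proof}
Pass to a subsequence having a stationary limit as above. Let $\nu$ be the law
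of its letters and $h_\nu$ their entropy rate. Fix a large integer $r$ and put
$R=10r$. Below, $o(1)$ refers to $L\to\infty$ with $r$ fixed.

\smallskip\noindent\emph{Step 1: a second point.}
Let $\tau$ be uniform on $\{0,\dots,L-R\}$ and independent of the path. Put
$y=y_\tau$ and $W=a_{\tau+1}\dots a_{\tau+R}$. We also write $W$ for the value
of this word, and $W_1,W_2$ for its first and last $r$ letters.

Given $W$, and independently of everything else, sample a sequence from $\nu$
conditioned to read $W$ at positions $1,\dots,R$. Let $U^-$ and $U^+$ be its
parts before and after $W$. If $W$ has $\nu$-probability zero, give $U^\pm$ a
dummy value. This has probability $o(1)$, and we exclude it from all events
below. By Lemma~\ref{lem:code} there is $z\in K$ with $zW\in K$ such that $z$ is
a function of $U^-$ and $zW$ is a function of $U^+$.

The law of $W$, on a fixed finite set, converges to its law under $\nu$, and the
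conditional laws of $U^\pm$ given $W$ do not depend on $L$. Hence
\begin{equation}\label{eq:info}
 I((W,y);U^\pm)=I(W;U^\pm)=\eta_r+o(1),
\end{equation}
where $\eta_r=\Ent_\nu(a_1,\dots,a_R)-Rh_\nu$. Note that $\eta_r/r\to0$ as
$r\to\infty$.

\smallskip\noindent\emph{Step 2: prediction.}
Put $t=r(\ell+\delta)$. Call $g\in O\subseteq G$ a \emph{fork} of $O$ if there
are $h_1,h_2,h_3\in O$ with $9r\ell\le d(g,h_i)\le R(\ell+\delta)$ and
$(h_i|h_j)_g<t$ for $i\ne j$. Let $O^0=O$ and let $O^{k+1}$ be the set of forks
of $O^k$.

Starting from $g\in O^k$ we can make $k$ successive moves along such legs. At
each move, by~\eqref{eq:four}, at least two legs have Gromov product less than
$t+\delta$ with the leg just used. Distinct choices lead to distinct endpoints:
apply~\eqref{eq:ltg} with $\kappa=t+\delta$ to the chain joining them through
the point where the choices first differ. So $O$ has at least $2^k$ points
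within $kR(\ell+\delta)$ of $g$. If $O$ has polynomial growth, every $g\in O$
therefore has a finite \emph{rank} $\max\{k:g\in O^k\}$.

For distinct $y,z\in K$ this applies to $O(y,z)=\{g:yg,zg\in K\}$. Let $k$ be
the rank of $e$. Among the $h\in O(y,z)^k$ with
$9r\ell\le|h|\le R(\ell+\delta)$, take the first maximal family, in some fixed
order, with pairwise Gromov products less than $t$. It has at most two members,
since $e$ is not a fork of $O(y,z)^k$. Let $P(y,z)$ be the set of straight words
of length $r$ which follow one of them. It is a Borel function of $(y,z)$, and
$|P(y,z)|\le2C_0^r$.

Return to the random points $y,z$ and suppose that $y\ne z$. Both $e$ and $W$ lie
in $O(y,z)$, and $9r\ell\le|W|\le R(\ell+\delta)$. If the rank of $W$ is at
least that of $e$, then maximality and Lemma~\ref{lem:words} give
$W_1\in P(y,z)$. Otherwise the same argument applies to $W^{-1}$ in
$O(yW,zW)=W^{-1}O(y,z)$. Thus $\{y\ne z\}$ is the union of the events
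\[ \mathcal F=\{y\ne z,\ W_1\in P(y,z)\},\qquad
   \mathcal B=\{y\ne z,\ W_2^{-1}\in P(yW,zW)\}. \]

\smallskip\noindent\emph{Step 3: the event $\mathcal F$.}
If $W_1$ and $U^-$ were conditionally independent given $y$, then
by~\eqref{eq:branch} the event $\mathcal F$ would have probability at most
$2C_0^rM^{-r}=2^{1-r}$. The relative entropy of the true law of $(y,W_1,U^-)$
with respect to this one is $I(W_1;U^-\mid y)$, which is at most $\eta_r+o(1)$
by~\eqref{eq:info}. The data processing inequality for the indicator of
$\mathcal F$ gives
\[ \Prob(\mathcal F)\le\frac{\eta_r+\log2+o(1)}{(r-1)\log2}. \]

\smallskip\noindent\emph{Step 4: the event $\mathcal B$.}
Cut $a_1\dots a_L$ into blocks of length $r$ and apply the chain rule
to~\eqref{eq:merge} from right to left. The point $y_i$ at the end of a block is
determined by $y_L$ and the later letters. Averaging over the $r$ offsets of the
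blocks, we find that the mean over $i$ of
$\Ent(a_{i-r+1},\dots,a_i\mid y_i)$ is at least $r\log M-o(1)$. Hence
$\Ent(W_2\mid yW)\ge r\log M-o(1)$, and by~\eqref{eq:info}
\[ \Ent(W_2\mid yW,U^+)\ge r\log M-\eta_r-o(1). \]
On the other hand, $(yW,U^+)$ determines $P(yW,zW)$. Revealing whether
$\mathcal B$ occurs gives
\[ \Ent(W_2\mid yW,U^+)\le\log2+\log(2C_0^r)
   +(1-\Prob(\mathcal B))\,r\log|A| . \]
As $M=2C_0$, we obtain
$(1-\Prob(\mathcal B))\,r\log|A|\ge(r-2)\log2-\eta_r-o(1)$.

\smallskip\noindent\emph{Step 5: conclusion.}
By Steps 3 and 4, we can fix $r$ so that $\Prob(y=z)\ge\log2/(2\log|A|)$ for all
large $L$. Since $y$ and $z$ are independent given $W$,
\[ \Prob(y=z)\le\sum_{w}\sum_{v\in K}\Prob(y=v)\,\Prob(z=v\mid W=w). \]
Here $w$ runs over a fixed finite set, and the last factor does not depend on
$L$. If $\Prob(y=v)\to0$ for every $v$, the right side would tend to $0$ by
dominated convergence. So this fails for some $v$, as claimed. \qed
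\end{proof}

\subsection{Finiteness}

\begin{theorem}\label{th:finite}
Let $G$ act by isometries on a metric space $E$, let $x\in E$ and let $X$ be a
cone. If $K=\overline{x\,T(X)}$ is compact and has few returns, then it is
finite.
\end{theorem}
\begin{proof}
It suffices to show that $\Sigma$ is finite, so assume that it is not. Call
$F\subseteq\Sigma$ \emph{saturated} if it contains every state which has $M$
successors in $F$.

\smallskip\noindent\emph{Every finite $F\subseteq\Sigma$ lies in a finite
saturated set.} Otherwise there are distinct states $t_1,t_2,\dots$ outside $F$
such that $t_k$ has $M$ designated successors in
$F_{k-1}=F\cup\{t_1,\dots,t_{k-1}\}$. Designate $M$ successors arbitrarily for
all other states. Given $L$, start uniformly in $F_k$ and move $L$ times to a
uniformly chosen designated successor. This is a branching path.

Since $y_i$ and $a_0,\dots,a_i$ determine $s_0$, we have
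$\Prob(y_i=v)\le|A|^{L+1}/|F_k|$ for all $i$ and $v$. Take $k$ so large that
these probabilities, and the probability of visiting $F$, are at most $1/L$. A
path avoiding $F$ stays in $F_k$, and in any case $y_L$ has at most $|F_k||A|^L$
values. Therefore
\begin{align*}
 \Ent(y_L)&\le\log|F_k|+\log2+\log|A|,\\
 \Ent(a_1,\dots,a_L,y_L)&\ge\log|F_k|+L\log M-\log|A| .
\end{align*}
So~\eqref{eq:merge} holds, while $\Prob(y_i=v)\le1/L$. This contradicts
Lemma~\ref{lem:atom}.

\smallskip\noindent\emph{Every finite saturated $F$ is avoided by a stationary
branching path.} Call a state $(a,y)$ \emph{near} if $d(y,z)<\eta$ for some
$(a,z)\in F$. Put $Z=\{za^{-1}:(a,z)\in F\}$. We choose $\eta>0$ so small that:
\begin{itemize}
\item some state is not near;
\item distinct points of $Z$ are at least $2\eta$ apart;
\item if $(a,y)\in\Sigma$, $z\in Z$ and $d(y,z)<\eta$, then $(a,z)\in\Sigma$.
\end{itemize}
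This is possible because $F\ne\Sigma$, the set $A\times Z$ is finite, and
$\Sigma$ is closed.

Suppose that a state $(a,y)$ has $M$ near successors $(a_i,ya_i)$, witnessed by
$(a_i,z_i)\in F$. The points $z_ia_i^{-1}\in Z$ are at distance less than $\eta$
from $y$, so they all equal one point $z$. Then $(a,z)$ is a state with $M$
successors in $F$. Hence $(a,z)\in F$, and $(a,y)$ is near. Consequently the
states that are not near form a non-empty compact set in which every state has
$M$ successors. Walking in this set and passing to a stationary limit proves the
claim.

\smallskip
By the two claims, for each finite subset of $K$ there is a stationary branching
path whose point $y_0$ almost surely avoids it. Choose such paths inductively,
so that the $L$-th avoids every point having probability at least $1/L$ under
one of its predecessors. Then each fixed $v\in K$ has probability $0$ under all
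but finitely many of them. By Lemma~\ref{lem:code} and stationarity, each path
satisfies
\[ \Ent(a_1,\dots,a_L\mid y_L)\ge\Ent(a_1,\dots,a_L\mid a_i,\ i>L)\ge L\log M, \]
since the middle term is $L$ times the entropy rate. Their segments of length
$L$ contradict Lemma~\ref{lem:atom}. \qed
\end{proof}

\section{Subgroups with a fixed point property}\label{sec:fix}

Fix $1<p<Q$ and a random cone $X$ as in Lemma~\ref{lem:cone}. Let $V$ be the
ultrapower of the real space $\ell^p(G)$ along a free ultrafilter on
$\mathbb N$. It is a Banach lattice on which $\lambda$ acts by lattice
isometries, and~\eqref{eq:rd} holds on $V$. By an \emph{affine action} of a
subgroup $H\le G$ we mean an affine action on $V$ with linear part $\lambda|_H$.
We first record two estimates in $V$.

\begin{lemma}\label{lem:returns}
If $D\subseteq V$ is compact and $\varepsilon>0$, then the set of $g$ such that
$\lambda(g)^{-1}v\in D$ for some $v\in D$ with $\|v\|\ge\varepsilon$ has
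polynomial growth.
\end{lemma}
\begin{proof}
Fix a finite $\varepsilon/4$-net of $D$. For each such $g$ there are net points
$v_1,v_2$ with $\|v_1\|\ge3\varepsilon/4$ and
$\|\lambda(g)v_2-v_1\|\le\varepsilon/2$. Suppose $m$ elements of $B_n$ share one
pair, and let $\nu$ be uniform on them. Then
$\varepsilon/4\le\|\lambda(\nu)v_2\|\le C(1+n)^Cm^{-\beta}\|v_2\|$, which bounds
$m$ polynomially. \qed
\end{proof}

\begin{lemma}\label{lem:min}
For non-negative $w_0,w\in V$ we have
$\Exp\|w_0\wedge\lambda(1_{X_n})w\|^p\to0$.
\end{lemma}
\begin{proof}
It suffices to prove, for $j\le n$, that
\[ \Exp\|w_0\wedge\lambda(1_{X_n})w\|^p\le
   |B_\delta|\,\|\varphi_j\|_\infty\|w_0\|^p
   +|B_{j+\delta}|\,\|\varphi_n\|_q\|w_0\|^{p-1}\|w\| , \]
and to let $n$ and then $j$ tend to infinity. As $X_n$ takes finitely many
values, this inequality passes to the ultrapower. So let $w_0,w\in\ell^p(G)$.

Fix $y\in G$. If some $h\in X_n$ has $(h|y^{-1})\ge j$, then $X_j$ meets the
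ball of radius $\delta$ about $\pi_j(y^{-1})$. This has probability at most
$|B_\delta|\|\varphi_j\|_\infty$. On this event we bound the minimum at $y$ by
$w_0(y)$, which gives the first term.

Off this event we use $\min\{s,t\}^p\le s^{p-1}t$. Let
$Y=\{(y,h)\in G\times S_n:(h|y^{-1})<j\}$. By H\"older's inequality, the total
contribution is at most
\[ \sum_{(y,h)\in Y}w_0(y)^{p-1}\varphi_n(h)\,w(yh)
   \le\|w_0\|^{p-1}\|\varphi_n\|_q\Bigl(\sum_{(y,h)\in Y}w(yh)^p\Bigr)^{1/p}. \]
If $(y,h)\in Y$ and $z=yh$, then $d(z,y)=n$ and $(y|e)_z>n-j$.
By~\eqref{eq:thin}, $y$ is within $j+\delta$ of the point at distance $n-j$ from
$z$ on a fixed geodesic $[z,e]$. So each $z$ occurs at most $|B_{j+\delta}|$
times in the last sum. \qed
\end{proof}

\subsection{Induced actions}

Given an affine action of $H$, choose $o:G\to V$ with $o(hg)=h\cdot o(g)$ for
$h\in H$. The vector $\omega(g,a)=\lambda(g)^{-1}(o(ga)-o(g))$ depends only on
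$Hg$ and $a$. The \emph{induced space} is $E=(H\backslash G)\times V$ with the
right action
\[ (Hg,v)\,a=\bigl(Hga,\ \lambda(a)^{-1}(v-\omega(g,a))\bigr). \]
Two points are at distance $\min\{1,\|v-v'\|\}$ if they lie over the same coset,
and at distance $1$ otherwise. This metric is complete and invariant. For
$b\in V$ put $x_b=(H,b-o(e))$. Then
\[ x_b\,g=\bigl(Hg,\ \lambda(g)^{-1}(b-o(g))\bigr), \]
and the stabiliser of $x_b$ in $G$ is the stabiliser of $b$ in $H$. We say that
$H$ \emph{carries} $X$ if $T(X)$ meets only finitely many cosets $Hg$.

\begin{lemma}\label{lem:centre}
Fix $H$ and an affine action of $H$. Almost surely, if $H$ carries $X$, then
$\overline{x_b\,T(X)}$ is compact for some $b\in V$.
\end{lemma}
\begin{proof}
There are countably many finite sets of cosets. So we may fix one, and consider
only cones with $T(X)$ inside its union. Let $w\in V$ be the sum of the lattice
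absolute values $|\omega(g,a)|$ over these cosets $Hg$ and over
$a\in B_{\ell+\delta}$.

For $g\in T(X)$ let $\nu_k^g$ be the distribution after $k$ steps of the walk
that starts at $g$ and moves to a uniformly chosen child. It is supported within
$k(\ell+\delta)$ of $g$, and its atoms are at most $2^{-k}$ by
Lemmas~\ref{lem:words} and~\ref{lem:children}. Put
$b_k(g)=\sum_h\nu_k^g(h)\,o(h)$. Then
\[ |b_{k+1}(g)-b_k(g)|\le\lambda(\nu_k^g)\,w . \]
By~\eqref{eq:rd}, $b_k(g)$ converges to some $b(g)$, with
$\|b(g)-b_k(g)\|\le C\theta^k$ for constants $C$ and $\theta<1$ independent of
$g$ and $X$. For fixed $k$, the vector
\[ \lambda(g)^{-1}(b_k(g)-o(g))=\sum_a\nu_k^g(ga)\,\omega(g,a) \]
takes finitely many values. Hence the vectors $\lambda(g)^{-1}(b(g)-o(g))$ form
a totally bounded set.

It remains to show that almost surely $b(g)$ does not depend on $g$. Since
$b(g)$ is the mean of $b$ over the children of $g$, it suffices to compare
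points at the same level. Fix a positive multiple $m$ of $\ell$ and
$g,g'\in S_m$. Let $\Omega$ be the event that $X$ is one of the cones considered
and $g,g'\in X_m$. On $\Omega$ put $\Delta_k=b_k(g)-b_k(g')$.

Fix $k_0$. As $\Delta_{k_0}$ takes finitely many values, $|\Delta_{k_0}|\le w_0$
for a non-random $w_0\in V$. Let $k\ge k_0$ and $n=m+k\ell$. Any $h,h'\in X_n$
are joined by a simple path in $X_n$ with steps at most $\delta$, so
$|o(h)-o(h')|\le\lambda(1_{X_n})w$. By averaging, the same bound holds for
$|\Delta_k|$. Hence
\[ |\Delta_k|\le\bigl(w_0\wedge\lambda(1_{X_n})w\bigr)
   +|\Delta_k-\Delta_{k_0}| . \]
Letting $k\to\infty$, Lemma~\ref{lem:min} gives
$\Exp[1_\Omega\|b(g)-b(g')\|]\le2C\theta^{k_0}$. As $k_0$ is arbitrary,
$b(g)=b(g')$ almost surely on $\Omega$. \qed
\end{proof}

\subsection{Termination of the descent}

An action without a fixed point now lets us pass to a smaller subgroup which
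still carries the cone. We use Theorem~\ref{th:finite} once to make each step,
and once more to show that there cannot be infinitely many steps.

\begin{theorem}\label{th:fix}
If $1<p<Q$, then $G$ has a finitely generated non-elementary subgroup all of
whose affine actions have a fixed point.
\end{theorem}
\begin{proof}
Suppose not, and choose an affine action without a fixed point for each finitely
generated non-elementary subgroup. There are countably many, so we can fix one
cone $X$ for which the conclusion of Lemma~\ref{lem:centre} holds for all of
them. Put $T=T(X)$. By Lemmas~\ref{lem:words} and~\ref{lem:children}, $T$ has
exponential growth. So every subgroup carrying $X$ is non-elementary.

We construct finitely generated subgroups $G=H_0>H_1>\cdots$ carrying $X$. Given
$H_j$, let $E_j$ be the induced space of its chosen action.
Lemma~\ref{lem:centre} gives $x_j=x_{b_j}\in E_j$ such that
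$K_j=\overline{x_jT}$ is compact. Put
\[ H_{j+1}=\langle\,g'g^{-1}:g,g'\in T,\ x_jg=x_jg'\,\rangle . \]
This group fixes $x_j$, so it lies in the stabiliser of $b_j$ in $H_j$. In
particular $H_{j+1}\ne H_j$, and for $g,g'\in T$
\begin{equation}\label{eq:cosets}
 H_{j+1}g=H_{j+1}g'\iff x_jg=x_jg' .
\end{equation}

We show, as part of the induction, that $K_j$ has few returns and is finite.
Pairs of points over the same coset are handled by Lemma~\ref{lem:returns},
since $g$ acts on their difference by $\lambda(g)^{-1}$. Pairs over different
cosets occur only for $j\ge1$. In that case the equivariant map
$E_j\to E_{j-1}$, $(H_jg,v)\mapsto x_{j-1}g$, sends $K_j$ into the finite set
$K_{j-1}$. By~\eqref{eq:cosets} it keeps the two points of such a pair distinct.
So their common returns lie in $\Ret_\varepsilon(K_{j-1})$ for a fixed
$\varepsilon>0$. Thus $K_j$ has few returns, and it is finite by
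Theorem~\ref{th:finite}.

By~\eqref{eq:cosets}, $H_{j+1}$ carries $X$. To see that it is finitely
generated, choose a representative in $T$ for each of the finitely many cosets
meeting $T$, and let $\bar g$ be the representative for $g$. The elements
$g\bar g^{-1}$ with $g\in T$ generate $H_{j+1}$. If $h=ga$ is a child of $g$,
then $h\bar h^{-1}=(g\bar g^{-1})(\bar ga\bar h^{-1})$. The last factor lies in
$H_{j+1}$ and takes finitely many values. Since every point of
$T\setminus X_\ell$ is a child, $H_{j+1}$ is finitely generated. This completes
the construction.

Now give $\prod_jE_j$ the invariant metric $\sup_j2^{-j}d_j$, and let
$x=(x_j)_j$. The set $K=\overline{xT}\subseteq\prod_jK_j$ is compact. Two of its
points at distance at least $\varepsilon$ differ in a coordinate
$j\le\log_2(1/\varepsilon)$, so $K$ has few returns. By Theorem~\ref{th:finite}
it is finite.

By~\eqref{eq:cosets}, the partitions of $T$ according to the value of $x_jg$
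become finer as $j$ grows. Each has at most $|K|$ classes, so two consecutive
ones coincide. Then $H_{j+2}=H_{j+1}$ for some $j$, a contradiction. \qed
\end{proof}

\section{Certificates for lower bounds}\label{sec:cert}

Let $F\subseteq G$ be finite and non-empty, and let $\mathcal R$ be a finite set
of words over $F^{\pm1}$ which are trivial in $G$. A tuple $c\in\ell^p(G)^F$
defines an action of the free group on $F$ by $f\cdot v=\lambda(f)v+c_f$. Put
\[ d_0v=(\lambda(f)v-v)_{f\in F},\quad
   d_0^*c=\sum_{f\in F}(\lambda(f)^{-1}c_f-c_f),\quad
   d_1c=(r\cdot0)_{r\in\mathcal R}. \]
These operators are given by explicit matrices over $\mathbb Z[G]$, and
$d_1d_0=0$. The \emph{lower norm} of an operator $D$ is
$\low(D)=\inf\{\|Dc\|_p:\|c\|_p=1\}$.

\begin{definition}
The pair $(F,\mathcal R)$ is a \emph{$p$-certificate} if the operators $d_0$ and
$c\mapsto(d_0^*c,d_1c)$ both have positive lower norm.
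\end{definition}

If $\langle F\rangle$ is non-amenable, then $d_0^*d_0$ is invertible on
$\ell^p(G)$ for $1<p<\infty$. Indeed, it equals $2|F|(1-\lambda(\nu))$ for a
symmetric probability measure $\nu$ whose support generates $\langle F\rangle$,
and $\|\lambda(\nu)\|<1$ by Kesten's theorem~\cite{Kesten} and interpolation.

\subsection{Soundness}

\begin{lemma}\label{lem:sound}
If $p>1$ and a $p$-certificate exists, then $p\le Q$.
\end{lemma}
\begin{proof}
As $\low(d_0)>0$, the group $H=\langle F\rangle$ has no F{\o}lner sequence. So
it is non-amenable and has distinct limit points $\xi,\xi'\in\partial G$.
Suppose that $p>Q$, and let $u$ separate them as in (F2). The tuple
$c=(\lambda(f)u-u)_f$ lies in $\ell^p(G)^F$ and satisfies $d_1c=0$. Put
$v=(d_0^*d_0)^{-1}d_0^*c$. Both $d_0^*$ and $d_1$ annihilate $c-d_0v$, so
$c=d_0v$. Thus $u-v$ is constant on $H$. Since $v$ vanishes at infinity,
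$u(\xi)=u(\xi')$, a contradiction. \qed
\end{proof}

\subsection{Completeness}

Extracting finitely many relations from a fixed point property by a limiting
argument is a standard device~\cite{Shalom,Stalder}. For property~(T), finite
certificates were found by Ozawa~\cite{Ozawa}.

\begin{lemma}\label{lem:complete}
If $1<p<Q$, then a $p$-certificate exists.
\end{lemma}
\begin{proof}
Let $F$ generate the subgroup $H$ of Theorem~\ref{th:fix}. It is non-amenable,
so $d_0^*d_0$ is invertible on $\ell^p(G)$ and on $V$. In particular
$\low(d_0)>0$.

Enumerate the relations among the elements of $F$, and let $\mathcal R_k$
consist of the first $k$. Suppose that no $(F,\mathcal R_k)$ is a certificate.
Choose unit vectors $c^k$ whose images under $d_0^*$, and under the operator
$d_1$ of $\mathcal R_k$, have norm at most $1/k$. They define a unit vector
$c\in V^F$ with $d_0^*c=0$ which respects every relation. So $c$ defines an
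affine action of $H$. If $b$ is a fixed point, then $c=-d_0b$ and
$d_0^*d_0b=0$. Hence $b=0$ and $c=0$, a contradiction. \qed
\end{proof}

\subsection{The algorithm}

Certificates refer to infinite-dimensional spaces, but lower norms can be
localised, as shown by Lindner and Seidel~\cite{LS} and by \v Spakula and
Willett~\cite{SW}. We need the following explicit form, which is proved in the
appendix.

\begin{lemma}\label{lem:local}
Let $D=\sum_{a\in B_t}D_a\lambda(a)$ with integer matrices $D_a$, and let
$\Lambda$ be the sum of the absolute values of all their entries. Let
$\low_n(D)$ be the lower norm of $D$ on functions supported in $B_{5n}$. Then
\[ 0\le\low_n(D)-\low(D)\le\Lambda\,(16\,t\,|B_\delta|/n)^{1/p}. \]
\end{lemma}

\begin{theorem}\label{th:lower}
Let $p>1$. A $p$-certificate exists if $p<Q$, and does not exist if $p>Q$. For
rational $p$, being a $p$-certificate is semidecidable, uniformly in $p$ and the
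presentation.
\end{theorem}
\begin{proof}
The first sentence is Lemmas~\ref{lem:sound} and~\ref{lem:complete}. The number
$\low_n(D)$ is the minimum of an explicit Lipschitz function on a
finite-dimensional unit sphere, so it is computable. By Lemma~\ref{lem:local}
the number $\low(D)$ is computable too, and its positivity is semidecidable.
\qed
\end{proof}

\begin{algorithm}[t]
\begin{algorithmic}
\Function{ConformalDimension}{presentation of $G$, $\varepsilon$}
  \State compute $\delta$ and $C_1$; \ $p_-\gets1$; \ $p_+\gets\infty$
  \While{$p_+-p_->\varepsilon$}
    \State advance the following tests, dovetailed over all rational $p>1$,
    \State all $n\ge2\delta$ and all $(F,\mathcal R)$:
    \State\quad on verifying $C_1m_n(p)<1$, set $p_+\gets\min\{p_+,p\}$
    \State\quad on verifying that $(F,\mathcal R)$ is a $p$-certificate,
           set $p_-\gets\max\{p_-,p\}$
  \EndWhile
  \State\Return $p_-$
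\EndFunction
\end{algorithmic}
\caption{Approximating $Q(G)$ for a one-ended hyperbolic group $G$.}
\label{alg}
\end{algorithm}

\begin{theorem}\label{th:main}
There is an algorithm which, given a finite presentation of an infinite
hyperbolic group $G$ and a rational $\varepsilon>0$, outputs a rational number
within $\varepsilon$ of $Q(G)$.
\end{theorem}
\begin{proof}
By Section~\ref{sec:prelim} it suffices to treat one-ended groups, for which we
run Algorithm~\ref{alg}. Its first test is semidecidable, because $m_n(p)$ is
the minimum of $\|\rho\|_p$ over an explicit rational polytope in $[0,1]^{S_n}$.
Its second test is semidecidable by Theorem~\ref{th:lower}. By
Theorems~\ref{th:upper} and~\ref{th:lower}, the inequalities $p_-\le Q\le p_+$
hold throughout. Moreover, every rational $p>1$ other than $Q$ eventually passes
one of the two tests. Hence the loop terminates. \qed
\end{proof}

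\begin{corollary}
The conformal dimension of an infinite hyperbolic group is a computable real
number. The relation $Q(G)<Q(G')$ between such groups is semidecidable from
their presentations.
\end{corollary}

\section{Conclusion}

We have shown that the Ahlfors regular conformal dimension of a hyperbolic group
can be approximated from both sides. Upper bounds come from a combinatorial
modulus at a single scale. Lower bounds come from a spectral gap for a finitely
generated subgroup, whose existence follows from the finiteness theorem. The
termination proof uses compactness and gives no explicit bound on the running
time. Nor does the algorithm decide whether $Q(G)$ equals a given rational
number.

\begin{thebibliography}{99}
\bibitem{BonkK} M.~Bonk and B.~Kleiner. Conformal dimension and Gromov
hyperbolic groups with 2-sphere boundary. \emph{Geom. Topol.} 9, 2005.
\bibitem{Bourdon} M.~Bourdon. Immeubles hyperboliques, dimension conforme et
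rigidit\'e de Mostow. \emph{Geom. Funct. Anal.} 7, 1997.
\bibitem{BK13} M.~Bourdon and B.~Kleiner. Combinatorial modulus, the
combinatorial Loewner property, and Coxeter groups. \emph{Groups Geom. Dyn.} 7,
2013.
\bibitem{BK15} M.~Bourdon and B.~Kleiner. Some applications of
$\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces. \emph{Groups
Geom. Dyn.} 9, 2015.
\bibitem{BP} M.~Bourdon and H.~Pajot. Cohomologie $\ell_p$ et espaces de Besov.
\emph{J. Reine Angew. Math.} 558, 2003.
\bibitem{CM} M.~Carrasco and J.~M. Mackay. Conformal dimension of hyperbolic
groups that split over elementary subgroups. \emph{Invent. Math.} 227, 2022.
\bibitem{Car13} M.~Carrasco Piaggio. On the conformal gauge of a compact metric
space. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46, 2013.
\bibitem{Car14} M.~Carrasco Piaggio. Conformal dimension and canonical
splittings of hyperbolic groups. \emph{Geom. Funct. Anal.} 24, 2014.
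\bibitem{DG} F.~Dahmani and D.~Groves. Detecting free splittings in relatively
hyperbolic groups. \emph{Trans. Amer. Math. Soc.} 360, 2008.
\bibitem{dlH} P.~de la Harpe. Groupes hyperboliques, alg\`ebres d'op\'erateurs
et un th\'eor\`eme de Jolissaint. \emph{C. R. Acad. Sci. Paris} 307, 1988.
\bibitem{Jol} P.~Jolissaint. Rapidly decreasing functions in reduced
$C^*$-algebras of groups. \emph{Trans. Amer. Math. Soc.} 317, 1990.
\bibitem{KL} S.~Keith and T.~Laakso. Conformal Assouad dimension and modulus.
\emph{Geom. Funct. Anal.} 14, 2004.
\bibitem{Kesten} H.~Kesten. Full Banach mean values on countable groups.
\emph{Math. Scand.} 7, 1959.
\bibitem{Kwapisz} J.~Kwapisz. Conformal dimension via $p$-resistance:
Sierpi\'nski carpet. \emph{Ann. Acad. Sci. Fenn. Math.} 45, 2020.
\bibitem{LS} M.~Lindner and M.~Seidel. An affirmative answer to a core issue on
limit operators. \emph{J. Funct. Anal.} 267, 2014.
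\bibitem{LN} A.~L\'opez Neumann. Top degree $\ell^p$-homology and conformal
dimension of buildings. arXiv:2204.05808.
\bibitem{Mackay} J.~M. Mackay. Conformal dimension via subcomplexes for small
cancellation and random groups. \emph{Math. Ann.} 364, 2016.
\bibitem{Nek} V.~Nekrashevych. Conformal dimension and self-similar groups.
arXiv:2610.19260.
\bibitem{Ozawa} N.~Ozawa. Noncommutative real algebraic geometry of Kazhdan's
property~(T). \emph{J. Inst. Math. Jussieu} 15, 2016.
\bibitem{Pansu} P.~Pansu. Dimension conforme et sph\`ere \`a l'infini des
vari\'et\'es \`a courbure n\'egative. \emph{Ann. Acad. Sci. Fenn. Ser. A I
Math.} 14, 1989.
\bibitem{Pap} P.~Papasoglu. An algorithm detecting hyperbolic groups. In
\emph{Geometric and Computational Perspectives on Infinite Groups}, DIMACS
Ser.~25, Amer. Math. Soc., 1996.
\bibitem{Shalom} Y.~Shalom. Rigidity of commensurators and irreducible lattices.
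\emph{Invent. Math.} 141, 2000.
\bibitem{SW} J.~\v Spakula and R.~Willett. A metric approach to limit operators.
\emph{Trans. Amer. Math. Soc.} 369, 2017.
\bibitem{Stalder} Y.~Stalder. Fixed point properties in the space of marked
groups. arXiv:0803.2592.
\bibitem{Tu} J.-L. Tu. Remarks on Yu's ``property A'' for discrete metric spaces
and groups. \emph{Bull. Soc. Math. France} 129, 2001.
\end{thebibliography}

\appendix
\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:zoom}}

Take $x_0\in X$ with $\pi_n(x_0)=g$. By~\eqref{eq:four}, some point of $X$ has
Gromov product at most $n$ with $x_0$. Follow a path $x_0,x_1,\dots$ in $X$
towards it, with steps at most $\delta$, and stop at the first $j$ with
$t=(x_0|x_j)\le n$. By~\eqref{eq:four}, $(x_0|x_i)\ge n-\delta$ for all
$i\le j$. Hence
\[ d(g,\pi_nx_i)\le3\delta,\qquad N-n\le d(g,x_i)\le N-n+3\delta . \]
In particular $(x_i|x_{i+1})_g\ge N-n-\delta$. By~\eqref{eq:thin} we have
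$d(g,x_j)\le(n-t)+\delta+(N-t)$, which gives $(x_0|x_j)_g\le\delta$. Therefore
\[ X'=\{\pi_{N-n-\delta}(g^{-1}x_i):i\le j\} \]
is a trace.

The points $g\,\pi_k(g^{-1}x_i)$ and $\pi_{n+k}(x_i)$ lie on geodesics from
$x_i$ to $g$ and to $\pi_n(x_i)$, respectively. The second point is at distance
$N-n-k$ from $x_i$, and the first is at most $3\delta$ further.
By~\eqref{eq:thin}, the two geodesics are $\delta$-close up to distance
$N-n-\frac32\delta$ from $x_i$. So the two points are at most
$\frac92\delta+\delta+\frac32\delta=7\delta$ apart. \qed

\subsection{Proof of Lemma~\ref{lem:crit}}

Assume that $m_n(p)\to0$. The \emph{shadow} of $g$ is the closed set of
endpoints of geodesic rays from $e$ through $g$. For a curve $\gamma$ of
diameter at least $d_0$, let $X_\gamma$ be the set of $g\in S_N$ whose shadow
meets $\gamma$. By~\eqref{eq:thin}, points of $S_N$ with intersecting shadows
are $\delta$-close. So $X_\gamma$ is connected. It contains two points with
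Gromov product at most an integer $\kappa$ independent of $\gamma$ and $N$.
Apply Lemma~\ref{lem:refine} with $J=\{\kappa+\delta\}$ and constant weight $1$.
This gives weights $\rho$ on $S_N$ with $\rho(X_\gamma)\ge1$ for all such
$\gamma$, and $\|\rho\|_p\to0$ as $N\to\infty$.

Given $k$, choose $N$ so that Gromov product $N$ corresponds to visual distance
comparable to $2^{-k}$. Then each shadow of level $N$ meets boundedly many
members of $\mathcal U_k$, and conversely. Give $U\in\mathcal U_k$ the total
weight of the shadows meeting it. Now (F1) yields $Q\le p$.

Conversely, let $p>Q$. The limits in $\partial G\times\partial G$ of pairs
$(x,y)$ with $(x|y)\le\delta$ form a compact set disjoint from the diagonal. By
(F2) and scaling, there are continuous functions $u_1,\dots,u_m$ of finite
$p$-energy with $\sum_i|u_i(\xi)-u_i(\xi')|\ge2$ on this set. So for large $n$
we have $\sum_i|u_i(x)-u_i(y)|\ge1$ whenever $x,y\in S_n$ and $(x|y)\le\delta$.
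The function
\[ \rho(g)=\sum_i\sum_{a\in B_\delta}|u_i(ga)-u_i(g)| \]
then satisfies $\rho(X)\ge1$ for every $n$-trace $X$. It lies in $\ell^p(G)$, so
$m_n(p)\le\|\rho|_{S_n}\|_p\to0$. \qed

\subsection{Proof of Lemma~\ref{lem:local}}

We use the standard construction of slowly varying partitions of unity on
hyperbolic graphs~\cite{Tu}. For $m<0$ let $\pi_m(y)$ be a formal symbol
depending only on $m$. For $0\le k\le n$ put
\[ U(y,k)=\{\pi_{|y'|-j}(y'):d(y,y')\le k,\ 3n\le j\le4n\},\qquad
   f_y=\sum_{k=0}^{n-1}1_{U(y,k)} . \]
Then $\|f_y\|_1\ge n^2$. The levels $m$ which occur lie in $[|y|-5n,|y|-2n]$.
For $m\ge0$, \eqref{eq:thin} shows that $\pi_m(y')$ is $\delta$-close to
$\pi_m(y)$. Hence $|U(y,n)|\le4n|B_\delta|$.

If $y,y'$ are adjacent, then $U(y',k)\subseteq U(y,k+1)$, and likewise with $y$
and $y'$ exchanged. Telescoping gives $\|f_y-f_{y'}\|_1\le8n|B_\delta|$. Define
$\psi_i(y)=(f_y(i)/\|f_y\|_1)^{1/p}$, where $i$ ranges over $G$ and the formal
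symbols. Each $\psi_i$ is supported in a ball of radius $5n$. Using
$|s^{1/p}-s'^{1/p}|^p\le|s-s'|$, we get
\[ \sum_i\psi_i(y)^p=1,\qquad
   \sum_i|\psi_i(ya)-\psi_i(y)|^p\le16\,t\,|B_\delta|/n\quad(a\in B_t). \]

The operator $D$ commutes with left translations, so
$\|D(\psi_ic)\|_p\ge\low_n(D)\|\psi_ic\|_p$ for every $c$. Moreover,
\[ D(\psi_ic)(y)=\psi_i(y)\,Dc(y)+\sum_a(\psi_i(ya)-\psi_i(y))\,D_a\,c(ya). \]
Taking $\ell^p$-norms over the pairs $(i,y)$ gives
\[ \low_n(D)\|c\|_p\le\|Dc\|_p+\Lambda(16\,t\,|B_\delta|/n)^{1/p}\|c\|_p . \]
This proves the upper bound. The lower bound holds by definition. \qed

\end{document}
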